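# Every prime count occurs in a positive proportion of short intervals

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Poisson conjecture predicts that a proportion $e^{-\lambda}\lambda^m/m!$ of the intervals $(n,n+\lambda\log n]$ contain exactly $m$ primes. We prove unconditionally that this proportion is bounded away from zero for every $\lambda>0$ and every $m\ge0$, with a bound that is uniform for $\lambda+m$ up to a small multiple of $\log\log x$. We also show that chains of large gaps begin at a positive proportion of primes, and we prove Ruzsa's conjecture on sets whose sum with the primes has density one. The main tool is a sieve weight, bounded in $L^2$, under which the primes in a window have a prescribed intensity.

## 1. Introduction

Write $p_i$ for the $i$th prime and $d_i=p_{i+1}-p_i$. In the statements below, $c$ and $C$ are positive absolute constants, and "large" means larger than an absolute constant.

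### Prime counts

Put
$$P_m(\lambda;x)=\frac1x\,\#\{n\le x:\ \pi(n+\lambda\log n)-\pi(n)=m\}.$$
Gallagher [10] deduced from a uniform Hardy–Littlewood conjecture that $P_m(\lambda;x)\to e^{-\lambda}\lambda^m/m!$. Freiberg [9] recently found the second-order term in this Poisson law under a similar hypothesis.

As he points out, it is not known unconditionally that the proportion is even positive. The previous results are these.

- For all fixed $\lambda$ and $m$, Freiberg [8] proved $P_m(\lambda;x)\ge x^{-o(1)}$.
- Mastrostefano [14] proved $P_m(\lambda;x)\gg_{\lambda,m}1$ when $\lambda$ is small in terms of $m$. In Sono's explicit version [25], $\lambda$ must be exponentially small in $m$.
- For $m=0$, positivity is trivial when $\lambda<1$, and the range was extended somewhat beyond $1$ in [4, 3].

To my knowledge, the case $m=0$ with any fixed $\lambda$, that is, a positive proportion of large gaps, has also been announced by OpenAI [20]. I have not been able to consult that preprint. I do not use it, and I claim no priority for that case.

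**Theorem 1.** *For every $\lambda>0$ and every integer $m\ge0$,*
$$\liminf_{x\to\infty}P_m(\lambda;x)>0 .$$
*More precisely, if $x$ is large, $\lambda\ge(\log x)^{-1/2}$ and $\lambda+m\le c\log\log x$, then*
$$P_m(\lambda;x)\ge\Big(\frac{\min(\lambda,1)}2\Big)^{\exp(C(1+\lambda+m))}.$$

This gives the conjectured order of magnitude in $x$ for every fixed $\lambda$ and $m$. The constant is far smaller than the Poisson value, and we do not prove that the limit exists.

### Gaps

Maier [13] proved that chains of $k$ consecutive large gaps occur infinitely often, and Ford, Maynard and Tao [7] increased the size of the gaps. We show that such chains have positive lower density.

**Theorem 2.** *If $x$ is large, $k\ge1$, $\lambda\ge1$ and $k^2\lambda\le c\log\log x$, then*
$$\#\{i:\ p_i\le x,\ \min(d_i,\dots,d_{i+k-1})>\lambda\log x\}\ge \pi(x)\exp(-e^{Ck^2\lambda}).$$

Banks, Freiberg and Maynard [2] showed that among any nine real numbers, some difference is a limit point of $d_i/\log p_i$. Merikoski [17] reduced nine to four. These results concern sparse sequences of gaps. With five numbers we obtain a positive proportion of all gaps.

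**Theorem 3.** *Let $\beta_1<\dots<\beta_5$ and $\varepsilon>0$. The set of $i$ for which $d_i/\log p_i$ is within $\varepsilon$ of some $\beta_b-\beta_a$ with $a<b$ has positive lower density.*

*Consequently, let $\mathcal L$ be the support of any weak limit point, as $x\to\infty$, of the distribution of $d_i/\log p_i$ over $p_i\le x$. Then $\mathcal L$ has bounded gaps in $[0,\infty)$, and $\mathcal L\cap[0,T]$ has measure at least $T/4-O_{\mathcal L}(1)$.*

### Arbitrary sets of shifts

OpenAI [19] recently obtained longer prime gaps by constructing prime-free translates of finite sets. Radomskii [23] extended the construction to sets of large diameter. Their results give the existence of a translate. We obtain a positive proportion of translates.

**Theorem 4.** *Let $N$ be large, $1\le q\le N$ and $1\le\lambda\le c\log\log N$. Let $S\subset[-N^2,N^2]$ be a set of at most $\lambda\frac{\varphi(q)}q\log N$ integers, and let $I$ be an interval of $N$ consecutive integers. For a proportion at least $\exp(-e^{C\lambda})$ of the $n\in I$ coprime to $q$, every element of $n+S$ is divisible by a prime $\le N^{1/4}$.*

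For $\mathcal C\subset\mathbb Z_{\ge0}$ put $\mathcal C(x)=\#(\mathcal C\cap[0,x])$. Ruzsa [24] showed that the sums $p+b$, with $p$ prime and $b\in\mathcal C$, can have density one while $\mathcal C(x)/\log x$ tends to infinity arbitrarily slowly. His Conjecture 1 says that this is best possible. Radomskii [23] proved Ruzsa's weaker Conjecture 2, in which every large integer is represented, and noted that his argument does not give Conjecture 1.

**Corollary 5 (Ruzsa's Conjecture 1).** *If the sums $p+b$, with $p$ prime and $b\in\mathcal C$, have density one, then $\mathcal C(x)/\log x\to\infty$.*

Let $p(q,a)$ be the least prime congruent to $a$ modulo $q$. Erdős [5] asked whether, for some fixed $\lambda>1$ and all large $q$, one has $p(q,a)>\lambda\varphi(q)\log q$ for $\gg\varphi(q)$ reduced classes. This holds for every $\lambda$.

**Corollary 6.** *If $q$ is large and $1\le\lambda\le c\log\log q$, then $p(q,a)>\lambda\varphi(q)\log q$ for at least $\varphi(q)\exp(-e^{C\lambda})$ reduced classes $a$.*

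In particular, $\max_a p(q,a)\gg\varphi(q)\log q\log\log q$ for every large $q$. Pomerance [22] proved the lower bound $(e^\gamma+o(1))\varphi(q)\log q$ for all $q$. The larger bounds in [22, 12] exclude moduli with many prime factors.

### The method

Suppose that $f$ is a divisor sum of mean zero that equals $1$ at primes. Heuristically, weighting $n$ by $\prod_h(1+c_hf(n+h))^2$ multiplies the chance that $n+h$ is prime by $(1+c_h)^2$. The moduli in this product are far too large. However, if $f$ is spread evenly over many logarithmic scales, the product can be truncated at little cost. This mechanism underlies the Maynard–Tao sieve [15]. With $c_h=-1$, it is the idea of [19, 23].

We allow arbitrary real $c_h$, so that a single weight removes primes from one region and adds them to another. We also bound the second moment of the weight without losing any power of $\log N$. By Cauchy–Schwarz, as in [11], this turns weighted statements into positive proportions.

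The small primes are handled by a finite random sieve, as in [1, 9]. The final step of sliding an interval follows [8, 14].

## 2. Transfer to a random model

Throughout, $N$ is large, $L=\log N$ and $z=\exp(L^{1/10})$. Implied constants are absolute unless stated otherwise. Besides the prime number theorem and Mertens' estimates, we use four standard facts.

**(F1)** There is an absolute $c_0>0$ such that, for each large $N$, there is a number $B$, equal to $1$ or to a prime $\gg\log\log N$, with
$$\sum_{\substack{u\le N^{0.49}\\(u,B)=1}}\max_{(b,u)=1}\Big|\#\{N<p\le2N:p\equiv b\ (u)\}-\frac{\pi(2N)-\pi(N)}{\varphi(u)}\Big|\ll Ne^{-c_0\sqrt L}.$$
This is the Bombieri–Vinogradov theorem with the exceptional modulus removed; see [16, proof of Theorem 3.2] or [6, §7].

**(F2)** An interval of length $y\ge2$ contains $O(y/\log y)$ integers with no prime factor $\le y$ other than $B$.

**(F3)** For $D>0$, we have $\#\{i:p_i\le x,\ d_i\le D\}\ll Dx/\log^2x$.

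**(F4)** The sum of $1/\varphi(r)$ over squarefree $r\le y$ coprime to $k$ is at least $\frac{\varphi(k)}k\log y$.

For (F2)–(F4) see [18, Chapter 3]. Fact (F3) follows by summing the upper-bound sieve for prime pairs.

### Notation

Fix an interval $I$ of $N$ consecutive integers, an integer $1\le q\le N$, and a set of integers $S\subset[-N^2,N^2]$ with $|S|\le L^2$. Write $\langle F\rangle$ for the average of $F(n)$ over the $n\in I$ coprime to $q$.

The *interval setting* is the special case $I=(N,2N]$, $q=1$, $S\subset[1,L^2]$. There we let $\chi_h(n)$ be the indicator that $n+h$ is prime.

Let $\mathcal P$ be the set of primes $p\le z$ other than $B$, and put
$$\rho=\prod_{p\in\mathcal P}(1-1/p)\asymp L^{-1/10}.$$
Let $\mathcal Q$ be the set of primes $p>z$ that divide neither $Bq$ nor any nonzero difference of elements of $S$. Only $O(L^5)$ primes above $z$ are omitted, so
$$\prod_{p\notin\mathcal Q}(1-1/p)=(1+o(1))\rho.\tag{2.1}$$
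Let $\mathcal R$ be the set of squarefree products of primes in $\mathcal Q$, including $1$. For $d\in\mathcal R$ with $d\le N$ we have $d/\varphi(d)=1+O(L/z)$.

Put
$$A(n)=\{h\in S:\ n+h\text{ is divisible by no prime in }\mathcal P\}.$$
Let $A$ be the random set obtained by choosing the residues $n\bmod p$, for $p\in\mathcal P$, independently and uniformly, subject to $p\nmid n$ when $p\mid q$. The symbols $\mathbb E$ and $\Pr$ refer to this model.

A *divisor sum of level $D$* is a function $F(n)=\sum_{d\mid n}a(d)$, where $a$ is supported on $\mathcal R\cap[1,D]$ and $|a(d)|\le L\cdot16^{\omega(d)}$. We write $M(F)$ for the mean value of a periodic function $F$. For a divisor sum, $M(F)=\sum_d a(d)/d$.

**Lemma 2.1.** *Let $T\subset S$ with $|T|\le L^{1/50}$. Let $F_h$, for $h\in T$, be divisor sums whose levels have product at most $N^{0.48}$. Let $v_h\ge0$ satisfy $\sum_{h\in S}v_h\le L^{1/8}$, and put*
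$$\Psi(A)=1_{T\subset A}\exp\Big(-\sum_{h\in A}v_h\Big).$$
*Then*
$$\Big\langle\Psi(A(n))\prod_{h\in T}F_h(n+h)\Big\rangle=\mathbb E\Psi(A)\prod_{h\in T}M(F_h)+O(z^{-1/2}).$$
*In the interval setting, for any $h_0\in S\setminus T$, the same formula holds with the average on the left conditioned on $n+h_0$ being prime, and with $\mathbb E$ conditioned on $h_0\in A$.*

*Proof.* Let $\mu$ be the probability measure used on the left. For squarefree $u$, let $\mu^*$ be the uniform measure on the classes $n\bmod u$ with $(n,u,q)=1$ in the first case, and with $(n+h_0,u)=1$ in the second. Under $\mu^*$, residues modulo distinct primes are independent, and $A(n)$ has the law used on the right.

Put $\Delta(u)=\max_b|\mu(b\bmod u)-\mu^*(b\bmod u)|$. With $u$ ranging over the squarefree integers up to $N^{0.49}$ coprime to $B$, we have
$$\Delta(u)\ll \frac L{\varphi(u)},\qquad\sum_u\Delta(u)\ll e^{-c_0\sqrt L/2}.\tag{2.2}$$
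In the first case, inclusion–exclusion over the divisors of $q$ gives $\Delta(u)\le N^{-1+o(1)}$. In the second case the pointwise bound is trivial. The summed bound follows from (F1), because shifting by $h_0$ changes each count by $O(L^2)$.

*Step 1: the small primes.* Put $\ell=\lceil L^{1/6}\rceil$ and $\ell'=\lceil L^{1/5}\rceil$. Replace the exponential in $\Psi$ by its Taylor polynomial of degree $\ell-1$. The error is at most $L^{\ell/8}/\ell!\le e^{-\ell}$. The result is a linear combination of indicators $1_{U\subset A}$ with $|U|\le2\ell$, and its coefficients have absolute sum at most $\exp(L^{1/8})$.

For such a $U$, let $X$ count the $p\in\mathcal P$ that divide $\prod_{h\in U}(n+h)$. The Bonferroni inequalities give
$$\Big|1_{U\subset A(n)}-\sum_{i<\ell'}(-1)^i\binom Xi\Big|\le\binom X{\ell'}.$$
The $\mu^*$-mean of the right side is at most
$$\frac1{\ell'!}\Big(\sum_{p\le z}\frac{2\ell}{p-1}\Big)^{\ell'}\le e^{-\ell'}.$$

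We obtain functions $\Psi^-(n)\le\Psi(A(n))\le\Psi^+(n)$ whose difference has $\mu^*$-mean $O(e^{-\ell})$. Each is a linear combination of indicators of residue classes. The moduli $d'$ divide $\prod_{p\in\mathcal P}p$ and satisfy $d'\le z^{\ell'}\le N^{0.01}$. For each modulus, the coefficients have absolute sum at most
$$1+\exp(L^{1/8})(2\ell)^{\ell'}\le\exp(L^{1/4}).$$

*Step 2: the large primes.* Put $k=L^{1/50}$ and expand each $F_h$, with coefficients $a_h(d_h)$. No prime in $\mathcal Q$ divides a difference of distinct shifts, so only pairwise coprime tuples $(d_h)$ contribute.

Such a tuple confines $n$ to one class $b$ modulo $d=\prod d_h\le N^{0.48}$, and $\mu^*(b\bmod d)$ is $1/d$ or $1/\varphi(d)$. By Step 1, the $\mu$-mean of $\Psi(A(n))1_{n\equiv b\,(d)}$ equals
$$\mu^*(b\bmod d)\int\Psi\,d\mu^*+O\Big(\frac{e^{-\ell}}d+\exp(L^{1/4})\sum_{d'}\Delta(dd')\Big).$$

For fixed $d$, the sum of $\prod|a_h(d_h)|$ over the tuples is at most $L^k(16k)^{\omega(d)}$. Cauchy–Schwarz and (2.2) give
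$$\sum_u(16k)^{\omega(u)}\Delta(u)\ll\Big(L\prod_{p\le N}\Big(1+\frac{256k^2}{p-1}\Big)\Big)^{1/2}e^{-c_0\sqrt L/4}\le L^{O(k^2)}e^{-c_0\sqrt L/4}.$$
The total error is therefore $O(1/z)$.

*Step 3: factorization.* Replace $\mu^*(b\bmod d)$ by $1/d$, which changes each term by a factor $1+O(L/z)$. Then drop the condition that the $d_h$ be pairwise coprime. We have $\sum_d|a_h(d)|/d\ll L^{17}$, and the part of this sum with $p\mid d$ is $O(L^{17}/p)$. So the two changes cost at most
$$L^{O(k)}\Big(\frac Lz+k^2\sum_{p>z}\frac1{p^2}\Big)\ll z^{-1/2}.$$
The remaining sum over $(d_h)$ is $\prod_h M(F_h)$. ∎

## 3. Weights in one variable

For $p\in\mathcal Q$ and $r\in\mathcal R$, put
$$\psi_p(n)=\frac{1-p\,1_{p\mid n}}{p-1},\qquad\psi_r=\prod_{p\mid r}\psi_p.$$
Since $M(\psi_p)=0$ and $M(\psi_p^2)=1/(p-1)$, we have
$$M(\psi_r\psi_{r'})=1_{r=r'}/\varphi(r).\tag{3.1}$$

**Lemma 3.1.** *For $z^2\le R\le N$ there is a linear combination $f_R$ of the $\psi_r$ with $\sqrt R<r\le R$ such that:*

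1. *$f_R$ is a divisor sum of level $R$ with coefficients $O(1)$;*
2. *$f_R(n)=1$ if $n$ is divisible by no prime $\le R$;*
3. *$M(|f_R|^i)\ll1/(\rho\log R)$ for $i=2,3,4$.*

*There is also a function $\nu$ that satisfies 1 and 2 with $R=N^{0.23}$ and has $M(\nu^2)\le4.35/(\rho L)$.*

*Proof.* Put $V=\prod_{p\in\mathcal Q,\,p\le R}(1-1/p)\asymp1/(\rho\log R)$. Given numbers $g_r\in[0,1]$ supported on $\mathcal R\cap[1,R]$, set
$$H=\sum_r\frac{g_r}{\varphi(r)},\qquad F=\frac1H\sum_rg_r\psi_r.$$
Then $F$ satisfies 2, and $M(F^2)\le1/H$ by (3.1). Its coefficients satisfy
$$|a(d)|=\frac dH\sum_{r:\ d\mid r}\frac{g_r}{\varphi(r)}\le\frac2{HV}.$$
So 1 holds whenever $H\gg\rho\log R$.

For $\nu$, take every $g_r=1$. By (F4) and (2.1), $H\ge(0.23+o(1))\rho L$, and $1/0.23<4.35$.

For $f_R$, fix a smooth $g:\mathbb R\to[0,1]$ supported in $(1/2,1)$ and equal to $1$ on $[0.6,0.9]$. Take $g_r=g(\log r/\log R)$. Consider the terms $r=pr'$ with $R^{0.6}\le p\le R^{0.7}$ and $r'\le R^{0.2}$. By (F4), they give $H\gg\rho\log R$. This proves 1, 2 and the case $i=2$ of 3.

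For $i=4$ we use a Fourier argument, as in [21, §4]. Write $g(t)=\int\hat g(y)e^{ity}\,dy$, where $\hat g$ decays rapidly. Then
$$f_R(n)=\frac1H\int\hat g(y)\prod_{p\in\mathcal Q,\ p\le R}\big(1+p^{iy/\log R}\psi_p(n)\big)\,dy.$$
If $p\nmid n$, the factor at $p$ has modulus at most $(1-1/p)^{-1}$. If $p\mid n$, it has modulus at most
$$u_p=\min(2,\ |y|\log p/\log R).$$
Since $HV\gg1$, Hölder's inequality gives
$$M(f_R^4)\ll\int|\hat g(y)|\prod_{p\in\mathcal Q,\ p\le R}\Big(1-\frac1p+\frac{u_p^4}p\Big)dy\le V\int|\hat g(y)|\exp\Big(16\sum_{p\le R}\frac{u_p}p\Big)dy.$$
Splitting the last sum at $R^{1/(2+|y|)}$ shows that it is $O(\log(2+|y|))$. Hence $M(f_R^4)\ll V$.

The case $i=3$ follows from $|f|^3\le f^2+f^4$. ∎

## 4. The main weight

Let $J$ be an integer, larger than a suitable absolute constant, with $J\le(\log L)/200$. Put
$$\delta=2^{-J}\ge L^{-1/200},\qquad K=4^J\le L^{1/100}.$$
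Let $s\in\{0,1\}$, and let $c_h$, for $h\in S$, be real numbers with
$$\sum_{h\in S}c_h^2\le JL,\qquad \gamma:=\max\big(1,\max_hc_h^2\big)\le L^{3/4}.\tag{4.1}$$

Put $t_0=0$ and $t_j=2^{-J-j}$ for $1\le j\le J$, so that $1/K\le t_j\le\delta/2$ for $j\ge1$. Let $f_j$ be the function $f_R$ with $R=N^{t_j}$. By (3.1), the functions $1,f_1,\dots,f_J$ are orthogonal with respect to $M$. By Lemma 3.1,
$$\sigma_j^2:=M(f_j^2)\le\frac{C_1}{\rho t_jL}\tag{4.2}$$
for an absolute constant $C_1\ge1$.

For $\mathbf j=(j_h)\in\{0,\dots,J\}^S$ put $t(\mathbf j)=\sum_ht_{j_h}$. Define
$$w(n)=\sum_{t(\mathbf j)\le1/100}\ \prod_{h:\ j_h\ne0}\frac{c_h}J\,1_{h\in A(n)}\,f_{j_h}(n+h).$$
Put
$$b_h=1+\frac{c_h^2}{J^2}\sum_{j=1}^J\sigma_j^2,\qquad Z(A)=\prod_{h\in A}b_h,\qquad Y(A)=\frac1{\rho L}\sum_{h\in A}c_h^2.$$
Our weight is
$$W(n)=e^{-sY(A(n))}\,\frac{w(n)^2}{Z(A(n))}.$$

Dividing by $Z$ stops $w^2$ from favouring translates with many survivors of the small primes. The factor $e^{-sY}$ is needed only for Theorem 4.

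Put $\kappa=1/(400C_1)$, and call $A$ *light* if $Y(A)\le\kappa J$.

**Proposition 4.1.** *For $G\subset A$ with $|G|\le2$ there are numbers $\theta_G=\theta_G(A)$ such that*
$$0\le\theta_G\le\Gamma_G:=\prod_{h\in G}(1+|c_h|)^2,\qquad\theta_G=\prod_{h\in G}(1+c_h)^2+O(\delta\Gamma_G)\ \text{ if $A$ is light},\tag{4.3}$$
*and such that the following hold, each up to an additive error $O(z^{-1/3})$.*

(a) $\langle W\rangle=\mathbb E\,e^{-sY}\theta_\varnothing$.

(b) *If $\tilde\chi_h(n)$ is the indicator that no prime $\le N^{1/4}$ divides $n+h$, then*
$$\langle W\tilde\chi_h\rangle\le\frac{4.35}{\rho L}\,\mathbb E\,1_{h\in A}e^{-sY}\theta_{\{h\}}.$$

(c) $\langle W^2\rangle\le\mathbb E\,e^{-2sY}(1+C_2\gamma KY)^K$, *where $C_2$ is absolute.*

*In the interval setting with $s=0$, we also have:*

(d) $\langle W\chi_h\rangle=\langle\chi_h\rangle\,\mathbb E[\theta_{\{h\}}\mid h\in A]$.

(e) *For $h\ne h'$,*
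$$\langle W\chi_h\chi_{h'}\rangle\le\langle\chi_h\rangle\frac{4.35}{\rho L}\,\mathbb E[1_{h'\in A}\theta_{\{h,h'\}}\mid h\in A].$$

*Proof.* Obtain $w_G$ from $w$ by replacing $1_{h\in A(n)}f_j(n+h)$ by $1$ for all $h\in G$ and $j\ge1$. Then $w(n)=w_G(n)$ whenever $\tilde\chi_h(n)=1$ for every $h\in G$.

Enlarge the model by variables $\xi_h$, for $h\in S$, uniform modulo the product of the primes in $\mathcal Q$ up to $N$. They are independent of each other and of $A$. In the model, we interpret $w_G$ by replacing $A(n)$ by $A$ and $f_j(n+h)$ by $f_j(\xi_h)$. Define
$$\theta_G(A)=\mathbb E[w_G^2\mid A]\,/\,Z(A).$$

*Step 1: proof of (4.3).* Summing first over the coordinates in $G$ gives
$$w_G=\sum_{\mathbf j\in\{0,\dots,J\}^{A\setminus G}}Q_G(t(\mathbf j))\prod_{h:\ j_h\ne0}\frac{c_h}Jf_{j_h}(\xi_h),$$
where
$$Q_G(t)=\sum_{\substack{\mathbf i\in\{0,\dots,J\}^G\\t(\mathbf i)\le1/100-t}}\ \prod_{h:\ i_h\ne0}\frac{c_h}J.$$
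We always have $Q_G(t)^2\le\Gamma_G$. If $t\le1/100-\delta$, the constraint on $\mathbf i$ is vacuous, and $Q_G(t)=\prod_{h\in G}(1+c_h)$.

Given $A$, the terms of $w_G$ with different $\mathbf j$ are orthogonal. Therefore
$$\theta_G(A)=\mathbb E'\big[Q_G(t(\mathbf j))^2\big]\prod_{h\in G}b_h^{-1}.$$
Here, under $\mathbb E'$, the indices $j_h$ for $h\in A\setminus G$ are independent. The index $j_h$ equals $0$ with probability $1/b_h$, and equals $j\ge1$ with probability $c_h^2\sigma_j^2/(J^2b_h)$. This proves the first part of (4.3).

If $A$ is light, then (4.2) gives
$$\mathbb E't(\mathbf j)\le\sum_{h\in A}\frac{c_h^2}{J^2}\sum_{j=1}^Jt_j\sigma_j^2\le\frac{C_1Y(A)}J\le\frac1{400}.$$
The saving of a factor $J$ here is the reason for using $J$ scales. Each $t_j$ is at most $\delta$, so the variance of $t(\mathbf j)$ is at most $\delta/400$. By Chebyshev's inequality, $t(\mathbf j)>1/100-\delta$ with probability $O(\delta)$.

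Also, (4.1) and (4.2) give
$$0\le b_h-1\ll\frac{c_h^2K}{\rho L}\ll L^{-0.14}\le\delta.\tag{4.4}$$
This proves the second part of (4.3).

*Step 2: the fourth moment in the model.* Expand $\mathbb E[w^4\mid A]$ as a sum over four index vectors. Each term factors over $h$. Each vector has at most $K/100$ nonzero entries, so at most $K$ shifts carry a nonzero index.

A shift with exactly one nonzero index contributes the factor zero, since $M(f_j)=0$. Now fix $h\in A$ and sum the absolute value of its factor over all nonzero quadruples of indices. By Hölder's inequality and Lemma 3.1, the result is at most
$$y_h:=\sum_{i=2}^4\binom4i|c_h|^i\max_jM(|f_j|^i)\ll\frac{\gamma Kc_h^2}{\rho L}.$$
Hence
$$\mathbb E[w^4\mid A]\le\sum_{\substack{T\subset A\\|T|\le K}}\prod_{h\in T}y_h\le\Big(1+\sum_{h\in A}y_h\Big)^K\le(1+C_2\gamma KY)^K.\tag{4.5}$$

*Step 3: transfer.* We have the pointwise relations
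$$w^2\tilde\chi_h\le w_{\{h\}}^2\,1_{h\in A(n)}\,\nu(n+h)^2$$
and, in the interval setting,
$$w^2\chi_h=w_{\{h\}}^2\chi_h,\qquad w^2\chi_h\chi_{h'}\le w_{\{h,h'\}}^2\,\chi_h\,1_{h'\in A(n)}\,\nu(n+h')^2.$$
Use these in (b), (d) and (e) respectively. In all five cases, expand the powers of $w$ or $w_G$ and apply Lemma 2.1 to each term. In (d) and (e), use the conditioned version with $h_0=h$.

The hypotheses of that lemma hold for the following reasons.

- Each term has divisor sums at no more than $K+1\le L^{1/50}$ shifts, and none at $h_0$.
- At each shift we have a product of at most four divisor sums with bounded coefficients. Its coefficients are $O(15^{\omega(d)})$.
- The product of the levels is at most $N^{0.04}$ in (c), and at most $N^{0.02+0.46}$ otherwise.
- The numbers $v_h$ equal $\log b_h+sc_h^2/(\rho L)$, or twice this in (c). By (4.1) and (4.4), their sum is $O(KJ/\rho)$, which is less than $L^{1/8}$.

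There are $L^{O(K)}$ terms, each with coefficient at most $L^{O(K)}$. The total error is therefore $L^{O(K)}z^{-1/2}\ll z^{-1/3}$.

The main terms add up to the corresponding expectations in the model. Since $w_G$ does not involve $\xi_h$ for $h\in G$, each factor $\nu^2$ contributes $M(\nu^2)\le4.35/(\rho L)$. This proves (a), (b), (d) and (e). Part (c) follows from (4.5) and $Z\ge1$. ∎

For a set $\mathcal E$ of integers, write $W(\mathcal E)=\langle W1_{\mathcal E}\rangle$. By Cauchy–Schwarz,
$$\langle1_{\mathcal E}\rangle\ge W(\mathcal E)^2/\langle W^2\rangle.\tag{4.6}$$

## 5. Prescribing the intensity of the primes

**Proposition 5.1.** *Work in the interval setting. Let $S$ be the disjoint union of at most ten intervals of integers $S_i$, each with at least $L^{1/3}$ elements. Let $\alpha_h\ge0$ be constant on each $S_i$, and put*
$$\Lambda=1+\frac1L\sum_{h\in S}(1+\alpha_h),\qquad\alpha^*=\max\big(1,\max_h\alpha_h\big).$$
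*Let $J$ be an integer with $C_3\Lambda\le J\le(\log L)/200$, where $C_3$ is a large absolute constant, and put $\delta=2^{-J}$. Then there is a weight $W\ge0$ with*
$$\langle W\rangle=1+O(\delta),\qquad\langle W^2\rangle\le(2\alpha^*)^{e^{2J}},\tag{5.1}$$
$$L\langle W\chi_h\rangle=\alpha_h+O(\delta(1+\alpha_h)),\tag{5.2}$$
*and, for $h\ne h'$,*
$$L^2\langle W\chi_h\chi_{h'}\rangle\le\mathfrak s(|h-h'|)\Big(4.35\,\alpha_h\alpha_{h'}+O\big(\delta(1+\alpha_h)(1+\alpha_{h'})\big)\Big).\tag{5.3}$$
*Here $\mathfrak s\ge0$ satisfies $\sum_{1\le d\le D}\mathfrak s(d)\le D$ for all $D>0$.*

*Proof.* Apply Proposition 4.1 with $s=0$ and $c_h=\sqrt{\alpha_h}-1$. Then $\sum c_h^2\le\Lambda L$, so each $c_h^2\le\Lambda L^{2/3}$, and (4.1) holds. Also $\gamma\le\alpha^*$ and $(1+|c_h|)^2\ll1+\alpha_h$.

We claim that if $|G|\le2$ and $\Pr(G\subset A)>0$, then
$$\Pr(A\text{ is not light}\mid G\subset A)\ll\exp(-L^{1/5}).\tag{5.4}$$
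The conditioning leaves the residues modulo distinct primes independent. Fix the residues for $p\le L^2$. By (F2), only $O(|S_i|/\log L)$ elements of $S_i$ survive these primes.

Modulo a prime $p>L^2$, the elements of $S$ are distinct. So $r$ given elements outside $G$ all survive $p$ with conditional probability
$$1-\frac r{p-|G|}\le\Big(1-\frac1p\Big)^r.$$
They therefore survive all the remaining primes of $\mathcal P$ with probability at most $(O(\rho\log L))^r$. Summing over subsets of the surviving elements gives
$$\mathbb E\big[2^{|(A\cap S_i)\setminus G|}\ \big|\ G\subset A\big]\le\exp(O(\rho|S_i|)).$$

Now $\rho|S_i|\ge L^{1/5}$. By Markov's inequality, $|A\cap S_i|\ll\rho|S_i|$ for every $i$, except with conditional probability $O(\exp(-L^{1/5}))$. Outside this exceptional event $Y(A)\ll\Lambda$, so $A$ is light if $C_3$ is large. This proves (5.4).

Since $L\langle\chi_h\rangle=1+O(1/L)$, parts (a) and (d) of Proposition 4.1 now give the first estimate in (5.1), and (5.2).

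In part (c), we always have $Y\le J/\rho\le L$. So the sets that are not light contribute at most $L^{O(K)}\exp(-L^{1/5})\le1$. Hence
$$\langle W^2\rangle\le(1+C_2\alpha^*KJ)^K+2\le(2\alpha^*)^{e^{2J}},$$
because $K=4^J$ and $J$ is large.

Finally, $\Pr(h,h'\in A)=\rho^2\mathfrak s(|h-h'|)$, where
$$\mathfrak s(d)=\prod_{p\in\mathcal P}\Big(\frac{p(p-2)}{(p-1)^2}+\frac p{(p-1)^2}1_{p\mid d}\Big).$$
Expand this product and use $\lfloor D/u\rfloor\le D/u$. All coefficients are nonnegative and each factor has mean $1$, so $\sum_{d\le D}\mathfrak s(d)\le D$.

If $h-h'$ is odd, the left side of (5.3) vanishes. If it is even, then $\mathfrak s(|h-h'|)\gg1$, and (5.3) follows from part (e), (4.3) and (5.4). ∎

Let $X_i(n)$ be the number of primes in $n+S_i$, and put $\mu_i=L^{-1}\sum_{h\in S_i}\alpha_h$. The bound on the partial sums of $\mathfrak s$ gives $\sum_{h\ne h'\in S_i}\mathfrak s(|h-h'|)\le|S_i|^2$. Therefore
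$$\langle WX_i\rangle=\mu_i+O(\delta\Lambda),\qquad\langle WX_i^2\rangle\le\mu_i+4.35\mu_i^2+O(\delta\Lambda^2).\tag{5.5}$$

## 6. Proofs of Theorems 1–3

In this section $N=\lfloor x/3\rfloor$, and intervals of shifts are intersected with $\mathbb Z$. We apply Proposition 5.1 with $J=\lceil C_4\Lambda\rceil$, where $C_4$ is a large absolute constant. This makes $\delta\Lambda^2$ smaller than any prescribed absolute constant.

The condition $J\le(\log L)/200$ holds in Theorems 1 and 2 when $c$ is small enough. It holds in Theorem 3 when $x$ is large in terms of the parameters.

### Proof of Theorem 1

*Step 1: an empty interval followed by many primes.* Take
$$S_0=(0,2\lambda L],\qquad S_1=(2\lambda L,3\lambda L].$$
Put $\alpha_h=0$ on $S_0$, and choose its value on $S_1$ so that $\mu_1=2(m+1)$. Then
$$\Lambda\asymp1+\lambda+m,\qquad\alpha^*\ll\frac{m+1}{\min(\lambda,1)}.$$
By (5.1) and (5.5),
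$$\langle WX_11_{X_1>m}\rangle\ge\langle WX_1\rangle-m\langle W\rangle\ge\frac{\mu_1}2,\qquad\langle WX_1^2\rangle\le5\mu_1^2.$$
Cauchy–Schwarz gives $W(\{X_1>m\})\ge1/20$. Also $W(\{X_0>0\})\le\langle WX_0\rangle\ll\delta\Lambda$.

So the set $\mathcal E=\{X_0=0,\ X_1>m\}$ has $W(\mathcal E)\ge1/30$. By (4.6), it contains at least $\sigma N$ integers of $(N,2N]$, where
$$\sigma=\tfrac1{900}(2\alpha^*)^{-e^{2J}}.$$
If $m=0$, every $n\in\mathcal E$ is counted by $P_0(\lambda;x)$. Assume now that $m\ge1$.

*Step 2: sliding the interval.* For $n\in\mathcal E$, let $q_1<\dots<q_{m+1}$ be the first $m+1$ primes after $n$. They all lie in $n+S_1$. Put $\Phi(y)=y+\lambda\log y$, and let $n'$ be any integer with
$$q_m\le\Phi(n')<q_{m+1}.\tag{6.1}$$
We have $\Phi(n)\le n+2\lambda L<q_m$ and $\Phi(q_1)>n+3\lambda L\ge q_{m+1}$. Hence $n<n'<q_1$. Thus $n'\le x$, and the primes in $(n',\Phi(n')]$ are exactly $q_1,\dots,q_m$.

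Consecutive values of $\Phi$ in this range differ by less than $2$. So (6.1) has at least $(q_{m+1}-q_m)/2$ solutions. Different prime gaps $(q_m,q_{m+1})$ give disjoint sets of solutions.

*Step 3: counting.* Each gap $(q_m,q_{m+1})$ arises from at most $|S_1|\le\Lambda L$ values of $n$. We therefore obtain at least $\sigma N/(\Lambda L)$ distinct gaps.

By (F3), at most half of them have length at most $c'\sigma L/\Lambda$, if $c'>0$ is a small absolute constant. The remaining gaps supply $\gg\sigma^2N/\Lambda^2$ integers $n'$.

So for every $m\ge0$ we have $P_m(\lambda;x)\gg\sigma^2/\Lambda^2$. Since $J\ll1+\lambda+m$ and
$$\log(2\alpha^*)\ll(m+1)\log\frac2{\min(\lambda,1)},$$
the theorem follows. ∎

The same proof, with $\Phi(y)=y+\lambda L$, applies to intervals of a common length, as considered in [9].

### Proof of Theorem 2

We use the first- and second-moment argument of [13, 7]. Take the single interval $S=(0,160k^2\lambda L]$ with $\alpha_h=1/(40k\lambda)$. Then $\Lambda\asymp k^2\lambda$. Let $X$ count the primes in $n+S$. By (5.5),
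$$\langle WX\rangle=4k+O(\delta\Lambda),\qquad\langle WX^2\rangle\ll k^2.$$
Let $U$ count the pairs of primes $p<p'$ in $n+S$ with $p'-p\le2\lambda L$. By (5.3),
$$\langle WU\rangle\le320k^2\lambda^2\Big(\frac{4.35}{1600k^2\lambda^2}+O(\delta)\Big)=0.87+O(\delta\Lambda^2)\le1.$$

Let $\mathcal E$ be the set of $n$ for which $n+S$ contains $k+1$ consecutive primes with all gaps greater than $2\lambda L$. There are at least $X-k$ runs of $k$ consecutive gaps in $n+S$, and each short gap spoils at most $k$ of them. Hence
$$X1_{\mathcal E}\ge X-k-kU.$$
It follows that $\langle WX1_{\mathcal E}\rangle\ge k$, and so $W(\mathcal E)\gg1$ by Cauchy–Schwarz.

By (4.6), $|\mathcal E|\gg2^{-e^{2J}}N$. Each run arises from at most $\Lambda L$ values of $n$, so there are $\gg2^{-e^{2J}}N/(\Lambda L)$ distinct runs. Since $2\lambda L\ge\lambda\log x$ and $J\ll k^2\lambda$, the theorem follows. ∎

### Proof of Theorem 3

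Translate the $\beta_a$ so that $\beta_1=1$. Fix $\eta>0$ smaller than $\varepsilon/2$ and smaller than every $\beta_{a+1}-\beta_a$. Let $S=(0,(\beta_5+\eta)L]$, and put
$$S_a=(\beta_aL,(\beta_a+\eta)L]\qquad(1\le a\le5).$$
Choose $\alpha_h$ on $S_a$ so that $\mu_a=100$. Put $\alpha_h=0$ on the five remaining intervals of $S$.

By (5.5) and Cauchy–Schwarz,
$$W(\{X_a>0\})\ge\frac{\langle WX_a\rangle^2}{\langle WX_a^2\rangle}\ge0.22.$$
Let $\mathcal E$ be the set on which at least two of $X_1,\dots,X_5$ are positive. Since $\sum_a1_{X_a>0}\le1+4\cdot1_{\mathcal E}$, we get $W(\mathcal E)\ge0.02$.

Discard those $n$ for which $n+S$ contains a prime outside the five blocks $n+S_a$. By (5.2), this removes weight $O(\delta\Lambda)$. By (4.6), $\gg N$ integers remain, where the constants may now depend on $\varepsilon$ and the $\beta_a$.

For each remaining $n$, two consecutive primes lie in different blocks. Their difference is within $\eta L$ of some $(\beta_b-\beta_a)L$. Each such pair arises from $O(L)$ values of $n$, so there are $\gg N/L$ pairs. This proves the first assertion.

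For the second assertion we argue as in [2]. The distributions are tight, by the prime number theorem. By the first assertion, any weak limit gives positive mass to the closed $\varepsilon$-neighbourhood of $\{\beta_b-\beta_a:a<b\}$, for every $\varepsilon>0$. Since $\mathcal L$ is closed, it contains one of these differences.

Choose a set $\beta_1<\dots<\beta_r$ of largest cardinality with no positive difference in $\mathcal L$. Then $1\le r\le4$, and maximality gives
$$(\beta_r,\infty)\subset\bigcup_{a\le r}(\beta_a+\mathcal L).$$
Both claims about $\mathcal L$ follow from this inclusion. ∎

## 7. Proofs of Theorem 4 and its corollaries

### Proof of Theorem 4

For a general set $S$, the concentration estimate (5.4) can fail, and we use the factor $e^{-Y}$ in its place. Apply Proposition 4.1 with $s=1$, all $c_h=-1$, and $J=\lceil C_5\lambda\rceil$, where $C_5$ is a large absolute constant. If $c$ is small, the hypotheses hold.

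We have $Y=|A|/(\rho L)$ and
$$\Pr(h\in A)\le\prod_{p\in\mathcal P,\ p\nmid q}(1-1/p)\le\frac{\rho q}{\varphi(q)}.$$
So $\mathbb EY\le\lambda$, and Jensen's inequality gives $M_0:=\mathbb Ee^{-Y}\ge e^{-\lambda}$.

If $A$ is light, then $\theta_\varnothing=1+O(\delta)$ and $\theta_{\{h\}}=O(\delta)$. If $A$ is not light, then $(1+Y)e^{-Y}\ll e^{-\kappa J/2}$. Parts (a) and (b) therefore give
$$\langle W\rangle=(1+O(\delta))M_0+O(e^{-\kappa J/2}+z^{-1/3}),$$
$$\sum_{h\in S}\langle W\tilde\chi_h\rangle\ll\delta JM_0+e^{-\kappa J/2}+L^2z^{-1/3}.$$
Let $\mathcal E$ be the set on which every $\tilde\chi_h$ vanishes. For $C_5$ and $N$ large, subtracting these estimates gives $W(\mathcal E)\ge M_0/2\ge e^{-\lambda}/2$.

Since $1+C_2KY\le(1+C_2K^2)e^{Y/K}$, part (c) gives
$$\langle W^2\rangle\le(1+C_2K^2)^K+1\le2^{e^{2J}}.$$
The theorem now follows from (4.6). ∎

### Proof of Corollary 5

Suppose that $\mathcal C(x)/\log x$ does not tend to infinity. Then, for some fixed $\lambda\ge1$, we have $\mathcal C(2N)\le\lambda\log N$ for infinitely many $N$. For such $N$, apply Theorem 4 with
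$$q=1,\qquad I=(N,2N],\qquad S=-(\mathcal C\cap[0,2N]).$$
If one of the resulting integers $n$ equals $p+b$ with $b\in\mathcal C$, then $p\le N^{1/4}$. At most $L^2N^{1/4}$ integers in $I$ have such a representation.

Hence $\gg_\lambda N$ integers in $(N,2N]$ are not of the form $p+b$, for infinitely many $N$. The sums therefore do not have density one. ∎

### Proof of Corollary 6

Take $N=q$, $I=[1,q]$ and
$$S=\Big\{hq:\ 0\le h\le\lambda\frac{\varphi(q)}q\log q\Big\}.$$
Apply Theorem 4 with $2\lambda$ in place of $\lambda$, and let $a$ be one of the resulting reduced classes.

Any prime $p\equiv a\pmod q$ with $p\le\lambda\varphi(q)\log q$ lies in $a+S$, so $p\le q^{1/4}$. This happens for at most $q^{1/4}$ classes. Discarding them and adjusting $c$ and $C$ proves the corollary. ∎

## References

1. W. Banks, K. Ford, T. Tao, *Large prime gaps and probabilistic models*, Invent. Math. 233 (2023).
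2. W. Banks, T. Freiberg, J. Maynard, *On limit points of the sequence of normalized prime gaps*, Proc. London Math. Soc. 113 (2016).
3. D. Bazzanella, A. Languasco, A. Zaccagnini, *Prime numbers in logarithmic intervals*, Trans. Amer. Math. Soc. 362 (2010).
4. A. Y. Cheer, D. A. Goldston, *Longer than average intervals containing no primes*, Trans. Amer. Math. Soc. 304 (1987).
5. P. Erdős, *On some applications of Brun's method*, Acta Sci. Math. (Szeged) 13 (1949).
6. K. Ford, B. Green, S. Konyagin, J. Maynard, T. Tao, *Long gaps between primes*, J. Amer. Math. Soc. 31 (2018).
7. K. Ford, J. Maynard, T. Tao, *Chains of large gaps between primes*, arXiv:1511.04468.
8. T. Freiberg, *Short intervals with a given number of primes*, J. Number Theory 163 (2016).
9. T. Freiberg, *Biases in the distribution of primes in short intervals*, arXiv:2609.33692.
10. P. X. Gallagher, *On the distribution of primes in short intervals*, Mathematika 23 (1976).
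11. D. A. Goldston, J. Pintz, C. Y. Yıldırım, *Primes in tuples IV: Density of small gaps between consecutive primes*, Acta Arith. 160 (2013).
12. J. Li, K. Pratt, G. Shakan, *A lower bound for the least prime in an arithmetic progression*, Q. J. Math. 68 (2017).
13. H. Maier, *Chains of large gaps between consecutive primes*, Adv. Math. 39 (1981).
14. D. Mastrostefano, *Positive proportion of short intervals containing a prescribed number of primes*, Bull. Aust. Math. Soc. 100 (2019).
15. J. Maynard, *Small gaps between primes*, Ann. of Math. 181 (2015).
16. J. Maynard, *Dense clusters of primes in subsets*, Compos. Math. 152 (2016).
17. J. Merikoski, *Limit points of normalized prime gaps*, J. London Math. Soc. 102 (2020).
18. H. L. Montgomery, R. C. Vaughan, *Multiplicative Number Theory I: Classical Theory*, Cambridge University Press, 2007.
19. OpenAI, *Improved long gaps between primes*, preprint, 2026.
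20. OpenAI, *Positive lower density of large prime gaps*, preprint, 2026 (cited from memory).
21. D. H. J. Polymath, *Variants of the Selberg sieve, and bounded intervals containing many primes*, Res. Math. Sci. 1 (2014).
22. C. Pomerance, *A note on the least prime in an arithmetic progression*, J. Number Theory 12 (1980).
23. A. Radomskii, *Additive complements to the primes and large gaps between Romanoff numbers*, arXiv:2610.14127.
24. I. Z. Ruzsa, *On the additive completion of primes*, Acta Arith. 86 (1998).
25. K. Sono, *Bounded intervals containing a given number of primes*, arXiv:2609.18414.
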